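\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\TV}{\operatorname{TV}}

\title{Positivity, mixing and irreducibility of Hurwitz spaces with bounded ramification indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

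\begin{document}

\begin{abstract}
We study Hurwitz spaces of degree $d$ covers of $\PP^1$ with alternating or symmetric monodromy, for large $d$, when no branch point is assumed to be simple or pure.

\smallskip\noindent
\textbf{Irreducibility:} Suppose that the ramification indices are bounded over all but one branch point and that the genus is at least $d(\log d)^{200}$. Then the space has two components if every index is odd, and is irreducible otherwise. In particular, polylogarithmically many branch points can suffice. The statement fails in genus of order $d\log d$.

\smallskip\noindent
\textbf{Positivity:} The main tool is a Poincar\'e inequality for braid group orbits, with an absolute constant, which we derive from the Hodge index theorem.
\end{abstract}

\maketitle

\section{Introduction}

For a list $\underline\eta=[\eta_1,\dots,\eta_r]$ of partitions of $d$, the Hurwitz space $\Hur(\underline\eta)$ parametrises the connected degree $d$ covers of $\PP^1$ with these ramification profiles. Write $v(\eta_i)$ for $d$ minus the number of parts of $\eta_i$, so that the genus $g$ of a cover is given by $\sum v(\eta_i)=2g+2d-2$. We always assume this sum is even. The monodromy group is locally constant, so
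$$\Hur^*(\underline\eta):=\{f\in\Hur(\underline\eta)\mid \text{the monodromy group of $f$ is $A_d$ or $S_d$}\}$$
is a union of components. Finding these components is the classical problem of the topological classification of meromorphic functions.

Clebsch~\cite{Cl} proved irreducibility for simple branching. Kluitmann~\cite{Klu} and Natanzon~\cite{N} allowed one arbitrary fibre, and Wajnryb~\cite{Wa} treated two. A profile is \emph{pure} if it has a single part greater than one. Liu and Osserman~\cite{LO} settled pure profiles in genus zero. Fried~\cite{Fr} settled $3$-cycles, where in positive genus the lifting invariant~\cite{S} separates two components. Mullane~\cite{M} used differentials of the second kind to treat covers with one non-pure profile and at least $3g+d-1$ simple branch points.

For general profiles the known results are stable ones. By the Conway--Parker theorem~\cite{FV,Wo}, the lifting invariant classifies the components for a fixed group once every conjugacy class that occurs is repeated often enough. Kulikov showed that for monodromy $S_d$ it is enough to have $3(d-1)$ simple branch points~\cite{Ku1}, or sufficiently many copies of one odd class with two fixed points~\cite{Ku2}. Thus in all these results either at most two profiles are non-pure, or one profile is repeated many times, the known bounds being at least linear in $d$. In this paper we require neither.

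\subsection{Irreducibility}
Fix an integer $e\geq2$. Call a partition \emph{bounded} if all of its parts are at most $e$, and a permutation bounded if its cycle type is. Let $t$ be the number of $\eta_i$ that are not bounded. Our hypothesis is
\begin{equation}\label{hyp}
\sum_{\eta_i\text{ bounded}}v(\eta_i)\ \geq\ (t+1)\,d\,(\log d)^{200}.
\end{equation}
For $t\leq1$ it holds as soon as $g\geq d(\log d)^{200}$.

\begin{restatable}{thm}{MainThm}\label{main}
Let $d\geq d_0(e)$. Suppose that $\underline\eta$ satisfies \eqref{hyp} and that at most one $\eta_i$ has pairwise distinct parts. Then $\Hur^*(\underline\eta)$ has exactly two components if all parts of all the $\eta_i$ are odd. Otherwise it is non-empty and irreducible.
\end{restatable}

The assumption on distinct parts is automatic for $t\leq1$.

\begin{ex}
Let $d$ be a large multiple of $12$ and $r\geq2(\log d)^{200}$. If all $r$ profiles equal $(2^{d/2})$, then $\Hur^*(\underline\eta)$ is irreducible. If they all equal $(3^{d/3})$, then it has two components.
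\end{ex}

Theorem~\ref{main} follows from a classification of braid orbits that needs no assumption on distinct parts or on the product. Let $\widetilde S_d$ be a Schur double cover of $S_d$, and write $\widetilde G$ for the preimage of a subgroup $G$. Two tuples $(x_i)$ and $(x_i')$ generating $G$ have \emph{the same lifting invariant} if there are lifts with $\tilde x_i'$ conjugate to $\tilde x_i$ in $\widetilde G$ for every $i$ and $\prod\tilde x_i=\prod\tilde x_i'$.

\begin{restatable}{thm}{BraidThm}\label{braid}
Let $d\geq d_0(e)$ and let $G$ be $A_d$ or $S_d$. Two generating tuples of $G$ whose cycle types satisfy \eqref{hyp} lie in the same orbit of the pure braid group if and only if they have the same lifting invariant.
\end{restatable}

\subsection{Sharpness}
We have not optimised the exponent $200$, but it cannot be lowered below $1$.

\begin{restatable}{thm}{SharpThm}\label{sharp}
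There is a constant $c>0$ such that, for infinitely many $d$, some $\underline\eta$ with all parts in $\{1,3,5\}$ has genus $g\geq cd\log d$ while $\Hur^*(\underline\eta)$ has at least three components.
\end{restatable}

Two cases lie outside our results. We say nothing in small genus, so the theorems of \cite{Fr,LO,M} are not subsumed. We also do not know whether Theorem~\ref{braid} persists when most profiles have unbounded parts.

\subsection{Positivity and mixing}
The proof of the Conway--Parker theorem finds equal entries in a tuple by the pigeonhole principle. This is unavailable when the tuple has $(\log d)^{O(1)}$ entries and the group has order $d!$. Instead we study a uniformly random tuple in the given braid orbit.

Consider a local statistic of a sheet, averaged over many groups of branch points. Such an average changes very little from one sheet to a neighbouring one. The difficulty is to show that it does not drift slowly across the cover. We exclude drift over a small group of branch points by a variant of Gleason's lemma (Lemma~\ref{gleason}). We then pass to the whole cover with a Poincar\'e inequality (Theorem~\ref{poincare}), which comes from the Hodge index theorem on covers of $\PP^2$ branched along lines. The outcome is that braids can move any bounded set of sheets at will (Theorem~\ref{mixing}).

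With this control we degenerate the cover so that it falls into two halves over all but a few branch points (Proposition~\ref{split}), and argue by induction on the degree. A cancellation argument (Proposition~\ref{cancel}) ensures that each of the $O(\log d)$ halvings has only an additive cost.

Several ingredients have precedents. Positivity of heights as a source of inequalities on moduli of curves appears in~\cite{Ha}. Gohm and K\"ostler~\cite{GK} observed that braid invariance makes a random sequence spreadable. Our entropy estimate is modelled on~\cite{KV}, Lemma~\ref{gleason} on~\cite{Gl,BGT}, and the use of random subproducts on~\cite{BCFLS}. Theorem~\ref{sharp} combines the full monodromy theorem of Roberts and Venkatesh~\cite{RV} with the construction of invariant quotients used in~\cite{FL,CLT}. We use the consequence of the classification of finite simple groups that a $6$-transitive group contains the alternating group.

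\section{Preliminaries}

\subsection{Hurwitz moves}
Permutations act on the right and $x^g=g^{-1}xg$. Every entry of a tuple carries a \emph{label}, which records its cycle type. We write $T\sim T'$, and call the tuples \emph{equivalent}, if they are related by moves $(x,y)\leftrightarrow(y,x^y)$ in which the labels travel with the entries. When the labels are in the same order, this means that $T$ and $T'$ lie in one pure braid orbit.

A \emph{block} is a run of consecutive entries, and $\pi(U)$ is the product of the block $U$. A \emph{subproduct} of $U$ is the product, in order, of a subset of its entries. For adjacent blocks we have
$$UV\sim V\,U^{\pi(V)}\sim V^{\pi(U)^{-1}}U.$$
The following standard consequences are used throughout.
\begin{itemize}
\item[(H1)] Any set of entries can be moved, unchanged and in order, to either end of a block containing it. A sub-block disjoint from this set is conjugated as a whole.
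\item[(H2)] A block with product $1$ commutes with every block. It can be conjugated by any element of the group generated by its own entries, or of the group generated by the other entries.
\end{itemize}

\subsection{Constants and systems}
Let $q=2\cdot e!$ and let $m$ be a multiple of $q$ that is large in terms of $e$. Put
$$M=(3m+1)m,\qquad k=20M,\qquad\lambda=\lceil(\log d)^3\rceil,\qquad L=\lambda^{60}.$$
Implied constants depend only on $e$, and $d$ is large in terms of $e$.

A \emph{system} is a set $\Omega$ of at most $d$ points, divided into at most $2\log_2d$ \emph{parts} $\Omega_j$, each of size at least $m$. The entries of a tuple on a system preserve every part, and a label records the cycle type on each part. Put $N=\prod\Alt(\Omega_j)$. A tuple is \emph{full} if the group it generates contains $N$. The \emph{weight on $\Omega_j$} of a set of labels is the sum of $|\supp x\cap\Omega_j|/|\Omega_j|$ over its bounded members $x$. Its \emph{weight} is the minimum of these numbers over the parts.

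\begin{lem}\label{six}
A tuple is full if the group it generates is transitive on the set $\Omega^{(6)}$ of choices of six ordered distinct points in every part.
\end{lem}

\begin{proof}
The commutator subgroup lies in $N$ and maps onto every factor. If it is proper, then two factors are linked by an isomorphism, and this isomorphism is induced by a unique bijection $\Omega_i\to\Omega_j$. The whole group preserves the graph of that bijection, which contradicts transitivity.
\end{proof}

\subsection{Lifts and characters}
The kernel of $\widetilde S_n\to S_n$ is written $\{\pm1\}$. For $n\geq8$ the group $\widetilde A_n$ is the universal central extension of $A_n$.

\begin{lem}\label{lifts}
Let $x\in S_n$. Conjugation by a cycle of $x$ of even length multiplies $\tilde x$ by $-\operatorname{sgn}x$. If $x$ has two cycles of equal length, then some odd permutation centralises $\tilde x$. If in addition $x$ has a cycle of even length, then some even permutation conjugates $\tilde x$ to $-\tilde x$.
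\end{lem}

\begin{proof}
Lifts of disjoint permutations anticommute when both are odd and commute otherwise. This gives the first statement. It also shows that a $2\ell$-cycle whose square is the product of two $\ell$-cycles of $x$ multiplies $\tilde x$ by $\operatorname{sgn}x$. Both conjugators are odd, and an odd $x$ has a cycle of even length. The remaining statements follow.
\end{proof}

A bounded permutation of at least $m$ points has two cycles of equal length. In particular its class does not split in the alternating group.

We use Roichman's bound~\cite{R} in the following form. There is an absolute $c>0$ such that, for $n\geq m$, if the longest row or column of the diagram of an irreducible character $\chi$ of $S_n$ has $n-j$ boxes, then
\begin{equation}\label{roichman}
|\chi(x)|\leq\chi(1)\exp(-cj|\supp x|/n).
\end{equation}

\begin{lem}\label{exist}
On a single part, take bounded labels of weight at least $\lambda$, and for each choose a conjugacy class of lifts. Then every element of the double cover of the correct parity is the product of a tuple in these classes whose image is full.
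\end{lem}

\begin{proof}
Let the part have $n$ points, and divide the labels into five groups of weight at least $\lambda/6$. The characters with a given $j$ satisfy $\sum\chi(1)^2\leq2n^{2j}$. By \eqref{roichman} and the Frobenius formula, the products from any one group therefore fill a coset of $A_n$. Choose the products of two of the groups so that they generate a group containing $A_n$.

The lifted products of the other three groups form sets $D_1,D_2,D_3$, each containing at least half of a coset of $\widetilde A_n$. If $D_1D_2$ were exactly half of a coset, then $D_1$ would be invariant under the group generated by $D_2D_2^{-1}$. That group maps onto $A_n$ and so equals $\widetilde A_n$, which is absurd. Hence $D_1D_2$ is more than half of a coset, and $D_1D_2D_3$ is a whole coset.
\end{proof}

\section{Positivity}

In this section $X$ is any finite set and $V=\RR^X$ has its standard inner product. Cycle types are unrestricted and all constants are absolute.

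\subsection{An inequality from the Hodge index theorem}
A \emph{decorated tuple} consists of permutations $y_1,\dots,y_n$ of $X$, vectors $u_i\in V$ fixed by $y_i$, and a vector $u_\infty$ fixed by $y_1\cdots y_n$. We require that $u_\infty+\sum u_i$ be orthogonal to every vector fixed by all the $y_i$. Braids act on decorated tuples: when $y_i$ is conjugated by $g$ the vector $u_i$ is translated by $g$, and $u_\infty$ never changes. For a block $I$ put
$$\mathcal E(I)=\max_{\varphi,\psi}\Big(2\Big\langle\sum_{i\in I}u_i,\varphi\Big\rangle+2\Big\langle u_\infty+\sum_{i\notin I}u_i,\psi\Big\rangle-|\varphi-\psi|^2\Big)\ \geq0.$$
Here $\varphi$ is fixed by the entries in $I$, while $\psi$ is fixed by $\pi(I)$ and by the entries outside $I$. The orthogonality condition makes the maximum finite.

Take $n$ lines $w=\alpha_i+\beta_is$ in $\CC^2$ with distinct slopes, whose intersection points have distinct $s$-coordinates. An intersection point determines the set $I$ of lines through it. A path from a base value of $s$ towards that point determines a braid after which the entries indexed by $I$ form a block. We evaluate $\mathcal E(I)$ after this braid.

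\begin{prop}\label{hodge}
Consider a random decorated tuple whose law has finite support and is invariant under pure braids. Then, summing over the intersection points,
$$\sum_I\EE\Big(\mathcal E(I)-\sum_{i\in I}|u_i|^2\Big)\leq\EE\Big(|u_\infty|^2-\sum_{i=1}^n|u_i|^2\Big).$$
\end{prop}

\begin{proof}
We may assume the law is uniform on one orbit $\mathcal D$. Let $Y$ be $\PP^2$ blown up at the centre of the projection $(s,w)\mapsto s$ and at the intersection points. Consider the following curves on $Y$:
\begin{itemize}
\item the exceptional section $C_\infty$, with $C_\infty^2=-1$;
\item the lines $C_i$, with $C_i^2=1-\#\{I\mid i\in I\}$;
\item for each $I$, the exceptional curve $C_I$ and the other component $C_I'$ of its fibre, both of square $-1$;
\item the fibre $s=\infty$.
\end{itemize}
They form a divisor with simple normal crossings. Its complement maps to the space of $n+1$ ordered distinct points of $\CC$. The fundamental group of that space is the semidirect product of the free group on $n$ generators with the pure braid group, and it acts on $\mathcal D\times X$. Let $\widetilde Y$ be the normalisation of $Y$ in the resulting cover. It has quotient singularities, so intersection numbers are defined and the Hodge index theorem applies.

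Let $C$ be one of the listed curves. The components of its preimage are disjoint, and they correspond to the orbits on the sheets of the fundamental group of a punctured tubular neighbourhood of $C$. So a function $\varphi$ on the sheets that is constant on these orbits defines a divisor $\varphi C$, namely the pullback of $C$ with each component weighted by $\varphi$. Counting sheets gives $(\varphi C)^2=C^2|\varphi|^2$, and $\varphi C\cdot\psi C'=\langle\varphi,\psi\rangle$ when $C$ and $C'$ cross.

For each $I$ and each decorated tuple, let $(\varphi_I,\psi_I)$ be the maximiser of least norm. This choice is invariant under the local monodromy. Put
$$D=u_\infty C_\infty+\sum_iu_iC_i+\sum_I(\varphi_IC_I+\psi_IC_I').$$
By the orthogonality condition, $D$ has degree zero on a general fibre of each component of $\widetilde Y$ over the $s$-line. Hence $D^2\leq0$. On the other hand,
$$D^2/|\mathcal D|=\EE\Big(-|u_\infty|^2+\sum_iC_i^2|u_i|^2+\sum_I\mathcal E(I)\Big),$$
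which gives the inequality.
\end{proof}

\subsection{A Poincar\'e inequality}
Let a tuple of length $r$ generate a finite group $G$ acting on $X$. Let $\OO$ be its orbit under Hurwitz moves and simultaneous conjugation by $G$, and let $(x_1,\dots,x_r)$ be uniformly random in $\OO$. We identify an interval $I$ of positions with the block that occupies it. Write $P_I$ for the orthogonal projection onto the vectors fixed by the entries of $I$.

\begin{thm}\label{poincare}
There is an absolute constant $C$ with the following property. Let $2\leq b\leq r/C$, and let $a$ be a $G$-equivariant function of $b$ entries with values in $(V^G)^\perp$. Write $a_I$ for its value on the block $I$. Then
$$\EE|a_{[1,b]}|^2\leq C\eta,\qquad\text{where}\quad\eta=\EE|a_{[1,b]}-a_{[b+1,2b]}|^2+\EE|a_{[1,b]}-P_{[1,4b]}a_{[1,b]}|^2.$$
\end{thm}

\begin{proof}
Let $\delta$ be a small absolute constant, and take $C$ large in terms of $\delta$. The numbers $\EE|P_{[1,j]}a_{[1,b]}|^2$ decrease with $j$, and by at most $\eta$ in total for $j\leq4b$. Choose $\ell\in[b,2b)$ for which the drop from $\ell$ to $\ell+1$ is at most $\eta/b$. The letters $S$ and $S'$ denote disjoint intervals of length $\ell$.

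For an interval $I$, let $G_I$ be the group generated by $\pi(I)$ and the entries outside $I$, and let $\Pi_I$ be the projection onto $V^{G_I}$. For $v\perp V^G$ put
$$Q_I(v)=\max_{\psi\in V^{G_I}}\big(2\langle v,\psi\rangle-|\psi-P_I\psi|^2\big).$$
This is a finite quadratic form, because $G_I$ and the entries of $I$ generate $G$. It satisfies $Q_I(v)\geq|\Pi_Iv|^2$.

Let $\mathcal H$ be the space of equivariant functions $u_S=u(S,G_S)$ whose values are orthogonal to $V^G$ and fixed by the entries of $S$. Give it the norm $\|u\|^2=\EE|u_S|^2$. Expectations such as $\EE\,Q_I(u_S)$ and $\EE\langle u_S,u'_{S'}\rangle$ depend neither on the positions of the two disjoint intervals nor on their order. Indeed (H1) makes them adjacent, and exchanging them conjugates the data of one by the product of the other, which fixes the data of the other.

\emph{Step 1. If $I$ is disjoint from $S$ and $2\leq|I|\leq\delta r$, then}
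\begin{equation}\label{far}
\EE\,Q_I(u_S)\leq2\delta\big(\|u\|^2+\EE\,Q_S(u_S)\big).
\end{equation}
Take $S=[1,\ell]$. Let $\psi$ be a maximiser for $Q_S(u_S)$ and put $u_\infty=u_S-(\psi-P_S\psi)$. This vector depends only on $(S,G_S)$. It is fixed by $\pi(S)$ and orthogonal to $V^{G_S}$, and it satisfies
$$P_Su_\infty=u_S,\qquad|u_\infty|^2=|u_S|^2+Q_S(u_S).$$
Let $z=(x_1\cdots x_r)^{-1}$, and decorate $(x_{\ell+1},\dots,x_r,z)$ by $u_\infty$ with all other vectors zero. A mapping class of the sphere that fixes the puncture of $z$ acts on $(x_1,\dots,x_r)$ as a braid followed by conjugation by a word in the entries. So it preserves $\OO$, and the law of the decorated tuple is invariant under pure braids.

Choose the lines so that $\lfloor(r-\ell)/|I|\rfloor$ disjoint sets of $|I|$ lines, none containing the line of $z$, are each concurrent. Vectors fixed by $G_I$ are fixed by the entries of $S$. So each of these points has $\mathcal E(I)\geq Q_I(u_S)$, and Proposition~\ref{hodge} gives \eqref{far}.

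\emph{Step 2. For such $I$ and every $u\in\mathcal H$,}
\begin{equation}\label{giant}
\EE|\Pi_Iu_S|^2=O\big(\delta\|u\|^2+\EE|u_S-u_{S'}|^2\big).
\end{equation}
The formula $(\mathcal Tu)_S=P_S\,\EE(u_{S'}\mid S,G_S)$ defines a self-adjoint contraction of $\mathcal H$. We have $Q_S(v-P_Sv)\leq|v|^2$, and the form $Q_S$ depends only on $(S,G_S)$. Jensen's inequality and \eqref{far} therefore give
$$\EE\,Q_S((\mathcal Tu)_S)\leq4\delta\big(\|u\|^2+\EE\,Q_S(u_S)\big)+2\|u\|^2.$$
Let $\mathcal H'$ be the sum of the eigenspaces of $\mathcal T$ with eigenvalue at least $1/2$, and let $\mu$ be the maximum of $\EE\,Q_S(u_S)$ on its unit ball. Then $\mu\leq16\delta(1+\mu)+8$, so $\mu\leq17$. Now \eqref{far} bounds the contribution of the $\mathcal H'$-component of $u$ by $O(\delta\|u\|^2)$. The other component has squared norm at most $2\langle u-\mathcal Tu,u\rangle=\EE|u_S-u_{S'}|^2$. This proves \eqref{giant}.

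\emph{Step 3.} Define $u\in\mathcal H$ by $u_{[1,\ell]}=P_{[1,\ell]}a_{[1,b]}$. Then
$$\|u\|^2\geq\EE|a_{[1,b]}|^2-\eta,\qquad\EE|u_S-u_{S'}|^2=O(\eta).$$
Let $I$ be the union of $n=\lfloor\delta r/\ell\rfloor$ consecutive intervals $S_1,\dots,S_n$ of length $\ell$. Replace each $S_i$ by the single entry $\pi(S_i)$, decorated by $u_{S_i}$, and give the other entries the vector $0$. Let $-u_\infty$ be the projection of $\sum u_{S_i}$ to the invariants of the new tuple. That tuple generates a group containing $G_I$, so $|u_\infty|\leq|\Pi_I\sum u_{S_i}|$. Comparing each $u_{S_i}$ with $u_S$ for one $S$ outside $I$, and using \eqref{giant}, we obtain
$$\EE|u_\infty|^2=n^2\,O(\delta\|u\|^2+\eta).$$

Apply Proposition~\ref{hodge} to lines in general position, bounding $\mathcal E$ from below by taking $\psi=0$. A pair $S_i,S_j$ contributes to the left side at least
$$\EE|P_{[1,2\ell]}(u_{[1,\ell]}+u_{[\ell+1,2\ell]})|^2-2\|u\|^2\geq2\|u\|^2-O(\eta).$$
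A pair formed by some $S_i$ and an undecorated entry contributes at least $-\eta/b$, by the choice of $\ell$. The other pairs contribute at least $0$. Since $r/b=O(n/\delta)$, we conclude that
$$n^2\|u\|^2\leq n^2\,O(\delta\|u\|^2+\eta/\delta).$$
For $\delta$ small this proves the theorem.
\end{proof}

\section{Mixing}

\begin{defn}
A block of a tuple on a system is \emph{mixing} if there are a probability distribution on its subproducts $w$ and a coset of $N$ with the following property. For any choice of at most $k$ points in each part, the joint law of their images under $w$ is pointwise within a factor $2$ of their law under a uniform element of the coset.
\end{defn}

A mixing block is full by Lemma~\ref{six}, and it remains mixing when conjugated by a permutation preserving the parts. The aim of this section is the following theorem.

\begin{thm}\label{mixing}
A full tuple with $t$ unbounded entries and weight at least $(t+1)L$ is equivalent to a tuple containing three disjoint mixing blocks.
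\end{thm}

At most $\log_2d!$ of the entries already generate the group. So by (H1) we may pass to a sub-tuple that satisfies the same hypotheses and has length $r\leq d^4$. Let $G$, $\OO$ and the random tuple $(x_1,\dots,x_r)$ be as in Theorem~\ref{poincare}. Put
$$K=\lambda^{14},\qquad\gamma=\lambda^{-6},\qquad\varepsilon=1/(32q\lambda^2).$$

\subsection{Averages over windows}
Let $X$ be a $G$-set with $|X|\leq\exp\lambda$. Let $f(U;p)\in[0,1]$ be a function of a block $U$ of length $n$ and a point $p\in X$, such that $f(U^g;p^g)=f(U;p)$. An interval $I$ of length $Kn\leq r/10$ is a union of $K$ consecutive \emph{windows} of length $n$. Write $f_I(p)$ for the average of $f(U;p)$ over these windows.

\begin{lem}\label{conc}
Let $I,I'$ be two such intervals. Let $g$ be the product of the entries in a fixed, possibly empty, set of positions contained in an interval of length at most $r/10$. Outside an event of probability $\exp(-10\lambda)$, we have $|f_I(p)-f_{I'}(p^g)|\leq\gamma$ for all $p$.
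\end{lem}

\begin{proof}
First let $I$ and $I'$ be disjoint and $g=1$. Let $\zeta_1,\dots,\zeta_{2K}$ be the values at $p$ on their windows, and let $s_i$ be $1$ on $I$ and $-1$ on $I'$. By (H1), the expectation of a product of $j$ distinct $\zeta_i$ depends only on $j$. Since $\prod(1+\theta s_i)=(1-\theta^2)^K$, expanding in $\theta$ gives
$$\EE\prod(1+\theta s_i\zeta_i)\leq(1+\theta^2)^K.$$
For $|\theta|\leq1/2$ it follows that $\EE\exp\big(\theta K(f_I(p)-f_{I'}(p))\big)\leq\exp(3K\theta^2)$. Hence $f_I$ and $f_{I'}$ differ somewhere by more than $\gamma/5$ with probability at most $2\exp(\lambda-\lambda^2/300)$.

Two arbitrary intervals are compared through a third that is disjoint from both. To treat $g$, take disjoint intervals $I_1,I_2$ on the same side of its positions, with $I_2$ the nearer. A braid moving $I_2$ past the factors of $g$ shows that $(I_1,I_2^{g^{\pm1}})$ has the same law as $(I_1,I_2)$, where the sign depends on the side. So the first case applies to this pair too.
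\end{proof}

Let $\nu_U$ be the law of the subproduct of a uniformly random subset of $U$. Write $\delta_p$ for the point mass at $p$ and $\TV$ for total variation distance, and put
$$\tau(U;p,p')=\TV(\delta_p\nu_U,\delta_{p'}\nu_U).$$

\begin{lem}\label{entropy}
For every braid invariant law on tuples and every fixed $p\in X$,
$$\EE\,\tau([2,n+1];p,p^{x_1})^2\leq2\lambda/n.$$
\end{lem}

\begin{proof}
Let $h(n)\leq\lambda$ be the expected entropy of $\delta_p\nu_{[1,n]}$. The block $[2,n+1]$ and its conjugate by $x_1^{-1}$ both have the law of $[1,n]$. So $\delta_p\nu_{[2,n+1]}$ and $\delta_{p^{x_1}}\nu_{[2,n+1]}$ both have expected entropy $h(n)$, and their mean is $\delta_p\nu_{[1,n+1]}$. Thus $h(n+1)-h(n)$ is the expected average of their relative entropies with respect to their mean. By the data processing inequality this decreases with $n$, so it is at most $\lambda/n$. Pinsker's inequality finishes the proof.
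\end{proof}

\subsection{Invariant sets of small diameter}
The next lemma is deterministic. For a set $\GG$ of permutations, $\GG^n$ denotes the set of products of $n$ of its elements.

\begin{lem}\label{gleason}
Let $|X|\leq\exp\lambda$, and let $\GG$ be a symmetric set of permutations of $X$ containing $1$. Let $\nu$ be a probability measure on $\GG$. Let $\mathcal W$ be a finite family of subsets of $\GG$, all of whose elements satisfy $y^q=1$. Suppose that a function $c$ on $X^2\times X^2$ satisfies the following for all $\xi,\xi'\in X^2$:
\begin{enumerate}
\item[(a)] $\TV(\delta_\xi\nu,\delta_{\xi'}\nu)\leq c(\xi,\xi')+\gamma$;
\item[(b)] $|c(\xi^g,\xi'^g)-c(\xi,\xi')|\leq\gamma$ for $g\in\GG$;
\item[(c)] at most a fraction $\lambda^{-5}$ of the $W\in\mathcal W$ contain some $y$ with $c(\xi,\xi^y)>\varepsilon$.
\end{enumerate}
Then every $p\in X$ lies in a subset of $p^{\GG^{6\lambda}}$ that is preserved by all but a fraction $O(1/\lambda)$ of the $W\in\mathcal W$.
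\end{lem}

\begin{proof}
For $\xi=(p,p')$ put $\partial\xi=\delta_{p'}-\delta_p$. For $0\leq j\leq3\lambda$ let
$$n_j=2\lambda(6\lambda+1)+(q+2)(3\lambda-j),$$
and note that $(n_0+1)\gamma\leq\varepsilon$. Call $\xi$ \emph{$j$-short} if
$$\|(\partial\xi^g)\nu^j\|_1\leq2^{1-j}\qquad\text{for all }g\in\GG^{n_j}.$$
Let $\beta_j$ be the maximum over $p$ of the fraction of $W$ containing some $y$ for which $(p,p^y)$ is not $j$-short. Then $\beta_0=0$. We claim that
\begin{equation}\label{rec}
\beta_{j+1}\leq\frac{\beta_j}{1-4/\lambda}+\frac{2}{\lambda^2}.
\end{equation}

Fix $p$ and consider the balls about $p$ in the graph of $j$-short pairs. Some ball $B$ of radius at most $2\lambda^2$ has the property that the next ball $B^+$ has at most $(1+1/\lambda)|B|$ points. Fix a shortest path from $p$ to each point of $B$. Say that $y$ \emph{blocks} that point if $c(\xi,\xi^y)>\varepsilon$ for some edge $\xi$ of its path. By Markov's inequality, apart from a fraction of $\mathcal W$ bounded by the right side of \eqref{rec}, every $y\in W$ has two properties:
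\begin{itemize}
\item $y$ blocks at most $|B|/\lambda$ points;
\item $(p',p'^y)$ is $j$-short for at least $4|B|/\lambda$ points $p'\in B$.
\end{itemize}
Such a $y$ maps at least $3|B|/\lambda$ unblocked points into $B^+$. At most $2|B|/\lambda$ points of $B^+$ fail to be unblocked points of $B$. So $p'^y=p''$ for some unblocked $p',p''\in B$, and
$$u:=\partial(p,p^y)=\partial(p,p'')-\partial(p,p')y.$$
Thus $u$ is a sum of at most $4\lambda^2$ terms $\partial\xi$ or $-\partial\xi^y$, where $\xi$ is $j$-short and $c(\xi,\xi^y)\leq\varepsilon$.

As $y^q=1$ we have $\sum_{i<q}uy^i=0$. For $g\in\GG^{n_{j+1}}$ this gives
$$\|ug\nu^{j+1}\|_1\leq\sum_{i<q}\|(uy^i-uy^{i+1})g\nu^{j+1}\|_1.$$
The right side is bounded by a sum of at most $4q\lambda^2$ terms $\|(\partial\xi^h-\partial\xi^{yh})\nu^{j+1}\|_1$ with $h\in\GG^{n_{j+1}+q}$. By (a) and (b), the signed measure $\delta_{\xi^h}\nu-\delta_{\xi^{yh}}\nu$ on $X^2$ has norm at most $4\varepsilon$. It is supported on translates of $\xi$ by $\GG^{n_j}$. So each term is at most $4\varepsilon\cdot2^{1-j}$, and the total is at most $2^{-j}$. Hence $(p,p^y)$ is $(j+1)$-short. This proves \eqref{rec}, and therefore $\beta_{3\lambda}=O(1/\lambda)$.

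Let $\equiv_n$ be the equivalence relation generated by the pairs $\xi$ with $\|(\partial\xi^g)\nu^{3\lambda}\|_1\leq2^{1-3\lambda}$ for all $g\in\GG^n$. Let $O_n$ be the class of $p$. These classes grow as $n$ decreases, and an element of $\GG^i$ maps each $\equiv_n$-class into an $\equiv_{n-i}$-class. If $p'\in O_0$, then
$$\|\partial(p,p')\nu^{3\lambda}\|_1\leq|X|\,2^{1-3\lambda}<2.$$
So the walks from $p$ and $p'$ can meet, and $O_0\subset p^{\GG^{6\lambda}}$.

Suppose that $O_{n-6\lambda-1}$ contains a point $p^g$, with $g\in\GG^{6\lambda}$, that is not in $O_{n-6\lambda}$. Then it contains the disjoint sets $O_n$ and $O_n^g$. Such a doubling cannot occur $2\lambda$ times in succession. Hence $O_{n-1}=O_n$ for some $n\leq n_{3\lambda}$. If $(p,p^y)$ is $3\lambda$-short, then $p^y\in O_n$, and so $O_n^y\subset O_{n-1}=O_n$. This $O_n$ is the required set.
\end{proof}

\subsection{Proof of Theorem~\ref{mixing}}
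Call a part \emph{small} if it has at most $2k+2$ points, and \emph{large} otherwise. A \emph{frame} consists of an ordered list of $k$ distinct points in each large part and an ordering of each small part. The set $\Phi$ of frames has $|\Phi|\leq\exp(\lambda/10)$. Put $X=\Phi^2$ and
$$n'=\Big\lfloor\frac r{30K^2}\Big\rfloor,\qquad n''=\Big\lfloor\frac{n'}{4K\lambda^{12}(t+1)}\Big\rfloor,\qquad b=Kn''.$$
Since $r\geq(t+1)L$, we have $n''\geq1$ and $r/n''=O((t+1)\lambda^{54})$.

Let $\sigma_I$ be the average of $\tau$ on pairs of frames, over windows of length $n''$. It is a function on $X$. Let $c_I$ be the average of $\tau$ on $X^2\times X^2$, over windows of length $n'$. Write $\sigma$ and $c$ for these functions on the last interval of the appropriate length. We call an event \emph{likely} if its probability is $1-O(1/\lambda)$.

\emph{Step 1. It is likely that Lemma~\ref{gleason} applies.}
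Let $\GG$ be the set of $g\in G$ such that translation by $g$ changes each of $\sigma$ and $c$ by at most $\gamma$. By Lemma~\ref{conc} the following are likely: all $\sigma_I$ are within $\gamma$ of $\sigma$, all $c_I$ are within $\gamma$ of $c$, and all entries lie in $\GG$. Let $\nu_0$ be the average of $\nu_U$ over the windows defining $c$. It is also likely that $\nu_0(\GG)\geq1-\gamma/2$. We let $\nu$ be $\nu_0$ conditioned on $\GG$, and then (a) and (b) hold.

For (c), consider a block $WI$ with $|W|=4b$ and $|I|=Kn'$. For $\xi\in X^2$, let $f(WI;\xi)$ be $1$ if $c_I(\xi,\xi^y)>\varepsilon/2$ for some entry $y$ of $W$, and $0$ otherwise. For any braid invariant law and fixed $\xi$, Lemma~\ref{entropy} and (H1) give
$$\EE f\leq32b\lambda/(n'\varepsilon^2)=O(\lambda^{-7}).$$
Let $H$ be the initial interval made of $K$ such blocks and let $H'$ be the next one. Choose $\xi$ maximising $f_H$. Given the entries of $H$, the law of the remaining entries is still braid invariant, so $\EE f_{H'}(\xi)=O(\lambda^{-7})$. Lemma~\ref{conc} then gives $\EE\max f_H=O(\lambda^{-6})$.

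Hence (c) is likely for the family $\mathcal W$ of the $K$ blocks $W$ occurring in $H$. The labels are in uniformly random order, so these blocks contain an unbounded entry with probability at most $4bKt/r\leq1/\lambda$.

\emph{Step 2. It is likely that $\sigma$ varies by at most $1/\lambda$ on every $G$-orbit in $X$.}
For $p\in X$ put
$$s_I(p)=\sum_{p'\in p^G}\sinh\big(\lambda^2(\sigma_I(p)-\sigma_I(p'))\big).$$
Define $\bar s_I$ in the same way with $\cosh$ in place of $\sinh$, and let $a_I=s_I/|\bar s_I|$. This is an equivariant function of $b$ entries. It is orthogonal to $V^G$ and has norm at most $1$. Changing values of $\sigma_I$ by $O(\lambda\gamma)$ changes $s_I(p)$ and $\bar s_I(p)$ by $O(\lambda^{-3})\bar s_I(p)$. So on the event of Step 1 all the $a_I$ agree up to $O(\lambda^{-3})$.

On the same event, fix $p$. For all but a fraction $O(1/\lambda)$ of the $W\in\mathcal W$, the orbit of $p$ under the entries of $W$ lies in $p^{\GG^{6\lambda}}$, and there $\sigma$ varies by $O(\lambda\gamma)$. Summing over $p$ shows that the average of $|a_I-P_Wa_I|^2$ over $\mathcal W$ is $O(1/\lambda)$. Each $W$ has the law of $[1,4b]$. So Theorem~\ref{poincare} gives $\EE|a_I|^2=O(1/\lambda)$.

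On a given orbit, $\bar s_I^2-s_I^2$ equals the constant
$$z=\sum_{p,p'}\exp\big(\lambda^2(\sigma_I(p)-\sigma_I(p'))\big),$$
and $\max\bar s_I\geq z/|X|$. Using the orbit with the largest $z$, we get $1-|a_I|^2\leq|X|^3/z$. If $\sigma_I$ varies by more than $1/\lambda$ on some orbit, then $z\geq\exp\lambda$, and so $|a_I|^2\geq1/2$. This has probability $O(1/\lambda)$.

\emph{Step 3. It is likely that $\sigma(F,F')\leq1/4$ whenever $F'\in F^N$.}
Take a uniformly random frame $F$, and consider the entries $x$ before the last $b$ positions. By Lemma~\ref{entropy}, the expected number of them with $\sigma(F,F^x)>1/\lambda$ is $O((t+1)\lambda^{57})$. It is likely that these entries have weight at least $(t+1)L/2$. So it is likely that for every part there are a frame $F$ and an entry $x$ such that
\begin{itemize}
\item $\sigma(F,F^x)\leq1/\lambda$, and
\item $x$ moves the first point $p$ of $F$ in that part, with $p^x\notin F$ if the part is large.
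\end{itemize}

Let $\sigma^*$ be the maximum of $\sigma$ over $G$-orbits. It is a pseudometric on $\Phi$, invariant under $G$ and under simultaneous reordering of the lists. By Step 2, $\sigma^*(F,F^x)\leq2/\lambda$.

In a large part, let $g$ be a $3$-cycle through $p^x$ and two points outside $F$ and $F^x$. It fixes $F$, so $\sigma^*(F^x,F^{xg})\leq4/\lambda$. These two frames differ in one point. By symmetry the same bound holds for all pairs of frames that differ in one point of this part.

In a small part, let $g$ be an even permutation of the part that does not commute with $x$. The pair $(F^g,F^{gx})$ is a reordering of $(F,F^x)$, and $(F^g,F^{xg})$ is a translate of it. So $\sigma^*(F^{gx},F^{xg})\leq4/\lambda$. These two frames differ by a non-trivial even reordering of this part alone. By symmetry the same bound holds, on each $N$-orbit, for a non-trivial conjugacy class of the group of even reorderings. Such a class generates that group in $O(1)$ steps.

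There are $O(\log d)$ parts. So every $N$-orbit has diameter $O(\lambda^{-1}\log d)\leq1/4$.

\emph{Step 4.} Fix a tuple in $\OO$ for which all these events occur. On each interval $I$ of length $b$ we have $\sigma_I\leq1/2$ for frames in the same $N$-orbit. So the average of $\nu_U$ over the windows of $I$ halves the norm of every signed measure on $\Phi$ having mass zero on each $N$-orbit. It also preserves this class of measures.

Let $\nu'$ be the convolution of these distributions over $\lambda$ consecutive intervals. It is a distribution on subproducts. For every frame $F$, the measure $\delta_F\nu'$ is within $2^{-\lambda}\leq|\Phi|^{-4}$ of a measure that is uniform on each $N$-orbit. The $N$-orbit of $F^w$ is determined by the parities of $w$ on the small parts. Condition $\nu'$ on the most probable pattern of parities, which has probability at least $1/|\Phi|$. This shows that the union of the $\lambda$ intervals is mixing. There is room for three disjoint such blocks. Finally, our tuple is conjugate to one that is equivalent to the original. \qed

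\subsection{Prescribing entries on a few sheets}

\begin{cor}\label{extract}
Let $T$ be a full tuple with $t$ unbounded entries. Let $B$ be a set of bounded labels such that the other labels have weight at least $(t+1)L$. Let $E$ be a subset of one part, possibly empty, with $|E|\leq k-12$. For the labels in $B$ prescribe either (i) cycle types on $E$ or (ii) permutations of $E$, compatibly with their cycle types.

Then $T\sim T_BT'$, where $T'$ is full and the entries of $T_B$ have labels $B$, preserve $E$ and act on it as prescribed. The same holds with the two blocks in the opposite order.

Suppose further that separating $E$ from the rest of its part gives a system on which $B$ has weight at least $L$. Then $T_B$ can be taken full on the new system in case (i), and full on $\Omega\setminus E$ in case (ii).
\end{cor}

\begin{proof}
We treat one label at a time. Its entry $x$ lies outside two of the three mixing blocks. Move $x$ to the right of one of these two and choose a subproduct $w$ of that block. Gather the factors of $w$ next to $x$, and use them to replace $x$ by $x^w$. (First move $x$ unchanged to their left, which conjugates them by $x$; or, equally well, start with $x$ on the left of the block. We use the second option.) Then move $x^w$ to the end of the tuple. The other mixing block survives, so what remains is full.

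Choose $w$ from the mixing distribution, conditioned on $x^w$ acting on $E$ as prescribed. This event depends only on the values of $w^{-1}$ on $E$, so it has positive probability. This proves the first assertion.

For the last assertion, form $\Omega^{(6)}$ from the parts on which fullness is claimed. The probability that $x^w$ takes one given element of $\Omega^{(6)}$ to another is at least a quarter of the same probability for a uniformly random permutation with the same cycle types on these parts.

By assigning labels at random, divide $B$ into $10\lambda$ batches of weight at least $\lambda$. Let $A_x$ be the operator on $\RR^{\Omega^{(6)}}$ that averages over the class of $x$. No sign character occurs in this representation. So \eqref{roichman} shows that the sum of $1-A_x$ over a batch is at least $c'\lambda$ on functions of mean zero, for an absolute $c'>0$.

Let $O$ be an orbit of the entries from earlier batches, with $|O|\leq|\Omega^{(6)}|/2$. Whatever the earlier choices, the next entry fails to preserve $O$ with probability at least $\langle(1-A_x)1_O,1_O\rangle/(4|O|)$. So with probability at least $0.9$ some entry of the batch fails to preserve $O$. Each batch therefore multiplies the expectation of the number of orbits minus one by at most $0.55$. With positive probability a single orbit remains at the end, and Lemma~\ref{six} applies.
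\end{proof}

We refer to an application of this corollary as \emph{extracting} $B$.

\section{Cancellation}

In this section the system has a single part $\Omega$, and a set of labels is fixed. Let $G$ be the symmetric group of $\Omega$ if some label is odd, and $\Alt(\Omega)$ otherwise.

\begin{defn}
A \emph{reserve} consists of seven disjoint sets $I_0,\dots,I_6$ of bounded labels and a possibly empty tuple $Z$ on further bounded labels. Each $I_j$ has weight at least $3L$ and contains an even number of odd labels. The tuple $Z$ has product $1$ and is centralised by an odd permutation. Writing $\Lambda_j$ for the union of $I_j$ with the labels of $Z$, we require the following.
\begin{itemize}
\item[(R1)] Every full tuple on $\Lambda_j$ is equivalent to $UZ$ with $U$ full.
\item[(R2)] Some non-trivial label in $\Lambda_j$ has the following property. For every permutation $y$ of its cycle type, every full tuple on $\Lambda_j$ is equivalent to $(y)U$ with $U$ full.
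\item[(R3)] If there is an odd label, then there is one outside $I_0,\dots,I_5$ and $Z$. The same holds for bounded labels having a cycle of even length.
\end{itemize}
\end{defn}

\begin{prop}\label{cancel}
Suppose that the labels contain a reserve and have weight at least $(t+3)L$, where $t$ of them are unbounded. Then full tuples with the same lifting invariant are equivalent.
\end{prop}

The important feature is that only one copy of $Z$ is required, however large it is.

\begin{proof}
\emph{Step 1. Let $T$ be full on a set of labels containing $\Lambda_j$. Assume that this set consists either of all the labels or only of bounded ones. Then $T\sim T'UZ$, where $U$ is full on $I_j$ and the bounded entries of $T'$ are any prescribed permutations of their cycle types.}

Extract a subset of $I_j$ of weight between $L$ and $L+1$ as a full block, and gather the rest of $\Lambda_j$ beside it. Let $x$ be the entry to the left of this full block on $\Lambda_j$. By (R2) we can apply
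$$(x)(y)U\sim(x^y)(y^{x^y})U,$$
and the block on $\Lambda_j$ is still full afterwards. Repeating this conjugates $x$ by any even permutation. Treat the entries in turn, and finish with (R1).

\emph{Step 2. A central extension of $\Alt(\Omega)$.}
For full tuples $U,U'$ on a union of some of $I_0,\dots,I_5$, write $U\approx U'$ if $TUZ\sim TU'Z$ for every tuple $T$ on the remaining labels. This relation is compatible with concatenation. By (H2) and the assumption on the centraliser of $Z$, it is preserved by conjugation by $G$. Also by (H2), a full $U$ with product $1$ satisfies $U^g\approx U$ for all $g\in G$.

By Lemma~\ref{exist}, choose full tuples $\Gamma_j$ on $I_j$ with product $1$, for $0\leq j\leq5$. Call a full tuple on $I_0$ a \emph{letter}. For each letter $a$ and each $1\leq j\leq5$, use Step 1 to choose a full tuple $a_j$ on $I_j$ with
$$a\,\Gamma_j\approx\Gamma_0\,a_j.$$
For a word $\omega$ of at most four letters define a tuple $\Theta(\omega)$ as follows. Replace the letters $a$ by tuples $a_j$, using distinct indices $j\geq1$, and append $\Gamma_j$ for every unused index, including $0$. We have $a_j\Gamma_l\Gamma_0\approx a_l\Gamma_j\Gamma_0$, and some index $l\geq1$ is always free. So the choice of indices does not matter up to $\approx$. Conjugating the defining relation of $a_j$ shows that $\Theta(\omega)^g\approx\Theta(\omega^g)$ for $g\in G$.

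Call two words of length at most two \emph{related} if substituting one for the other preserves $\Theta$ up to $\approx$, whenever both resulting words have length at most four. We have the following relations.
\begin{itemize}
\item $\Gamma_0$ is related to the empty word.
\item $ab$ is related to $b\,a^{\pi(b)}$, by Hurwitz moves.
\item $ab$ is related to a single letter $a*b$, since Step 1 gives $a_1b_2\Gamma_0\approx(a*b)\Gamma_1\Gamma_2$.
\item For every $a$, some $ab$ is related to the empty word. Indeed Step 1 gives $\Gamma_1\Gamma_2\approx a_1U$, and then $U\Gamma_0\approx b\,\Gamma_2\approx b_2\Gamma_0$.
\end{itemize}
So the monoid $\mathcal Q$ presented by the letters and all related pairs is a group. The product map makes it a central extension of $\Alt(\Omega)$, and $G$ acts on it by conjugating letters.

We claim that, for words of length at most three, the class of $\Theta(\omega)$ depends only on the image of $\omega$ in $\mathcal Q$. Given any word $\omega_1\cdots\omega_n$, define letters by
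$$l_0=r_n=\Gamma_0,\qquad l_i=l_{i-1}*\omega_i,\qquad r_{i-1}=\omega_i*r_i.$$
As $i$ varies, all the tuples
$$\Theta(l_ir_i),\qquad\Theta(l_{i-1}\omega_ir_i),\qquad\Theta(l_{i-1}\omega_i\omega_{i+1}r_{i+1})$$
lie in one class, which for $n\leq3$ is the class of $\Theta(\omega)$. The letter $l_i$ depends only on a prefix of the word, and $r_i$ only on a suffix. Hence applying a relation anywhere in the word does not change this class. The claim follows, and we may regard $\Theta$ as defined on $\mathcal Q$.

By universality there is a unique homomorphism $\rho\colon\widetilde{\Alt}(\Omega)\to\mathcal Q$ over $\Alt(\Omega)$. By uniqueness it is $G$-equivariant. Write $\Theta_h=\Theta(\rho(h))$.

\emph{Step 3.} By Step 1, two full tuples with the same lifting invariant are equivalent to $T\Theta_1Z$ and $T'\Theta_1Z$, where $T$ and $T'$ have their labels in the same order. Choose entrywise conjugate lifts with equal products.

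Suppose the two lifts of some entry of $\Theta_1Z$ differ. Then that entry has even order. By (R3) and Lemma~\ref{lifts}, we may change its lift together with the lift of an entry of $T'$. So we may assume that the lifts of $T$ and $T'$ have equal products.

We may also assume that corresponding lifts in $T$ and $T'$ are conjugate by even permutations. This is automatic for odd entries. If an even entry needs an odd conjugator, then $T'$ has an odd entry by (R3). The standard pure braid linking these two entries conjugates the even one by an odd permutation, and all other even entries by even permutations.

Let $x'=x^g$ be an entry of $T'$, where $x$ is the corresponding entry of $T$ and $g$ is such an even conjugator. Let $a$ and $\bar a$ be letters representing $\rho(\tilde g)$ and its inverse. Hurwitz moves give
$$(x^g)\,\bar a_1a_2\sim\bar a_1\,(x)\,a_2\sim(x)\,\bar a_1^{\,x}a_2.$$
Inside the whole tuple we can therefore make the replacements
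$$\Theta_h\,(x')\ \longrightarrow\ (x')\,\Theta_{h^{x'}}\ \longrightarrow\ (x)\,\Theta_{h'},\qquad\text{where }\tilde xh'=h\tilde x'.$$
Start with $\Theta_1$ on the left of $T'$ and pass it through all the entries in this way. We arrive at $T\Theta_hZ$, and $h=1$ because the lifted products agree.
\end{proof}

\begin{cor}\label{smallsupport}
Suppose that the labels have weight at least $(t+3)L$, and that the bounded labels moving at most $k-12$ points have weight at least $30L$. Then full tuples with the same lifting invariant are equivalent.
\end{cor}

\begin{proof}
Set aside two labels for (R3), form the $I_j$ from labels of small support, and let $Z$ be empty. Then (R1) is trivial, and (R2) is Corollary~\ref{extract} with $E=\supp y$.
\end{proof}

\section{Degeneration to disconnected covers}

\subsection{An abelian model}
When the supports are large, $Z$ will be a tuple of commuting permutations. Hurwitz moves only reorder such a tuple.

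\begin{lem}\label{model}
Consider bounded labels on $d$ points, each moving more than $k-12$ points, of weight at least $(\log d)^{190}$. Then the points can be divided into \emph{cells} of size $m$ and one set $R$ with $m\leq|R|<2m$ so that the following holds. There are $\lceil100\log_2d\rceil$ disjoint sets of labels, called \emph{colours}, and for each label in a colour a permutation of its cycle type, called its \emph{model}, such that:
\begin{itemize}
\item the models commute and preserve $R$ and every cell;
\item the models of each colour have product $1$, and have weight at least $30L$ on $R$ and on every cell;
\item every cell supports an odd permutation commuting with all the models.
\end{itemize}
\end{lem}

\begin{proof}
For $1\leq\ell\leq e$, a \emph{packet of type $\ell$} is a collection of $q/\ell$ cycles of length $\ell$. Divide the cycles of each label into packets, with fewer than $eq$ points left over. Take $|R|\equiv d\pmod m$. Assign to $R$ the leftover cycles, one non-trivial packet, and enough further packets to fill it.

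By the pigeonhole principle, for some $s$ there are $\gg(d/s)(\log d)^{189}$ labels that have one cycle type on $R$ and between $s$ and $2s$ non-trivial packets outside $R$. Keep these labels, and let them all act on $R$ by the same permutation. Divide every cell into \emph{places}, each a copy of $\ZZ/q$. A packet of type $\ell$ will act on a place as translation by $q/\ell$. Translation by $1$ on a single place is then the required odd permutation.

Let $D$ be the largest power of $2$ not exceeding $\max(1,s/(4e))$. Group the places into bins, with $e$ or $e+1$ \emph{small} bins of each size $1,2,\dots,D/2$, and all other bins \emph{big} of size $D$. The packets of a label can be placed so that each bin receives a single type. To see this, fill the bins in decreasing order of size. When a bin of size $j$ is reached, more than $e(j-1)$ packets remain, so $j$ of them have the same type.

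The small bins hold fewer than $s$ places. So each label is non-trivial on at least one and at most $16e$ big bins, and we take these to be the first ones. All the permutations now lie in a quotient of one group $(\ZZ/q)^n$ with $n=O(\log d)$. Every sequence of more than $q(1+n\log q)$ elements of this group has a non-empty subsequence with sum zero~\cite[Theorem 1.1]{AGP}. Hence we obtain $\gg(d/s)(\log d)^{188}$ disjoint non-empty bundles of labels, each with product $1$.

We may permute the places separately for each bundle. A bundle acts non-trivially on at least $D\gg s$ places, so $O(d/s)$ bundles can be made to cover every place. Let each colour consist of $30mL$ such coverings. In total this uses $O((d/s)(\log d)^{181})$ bundles, which are available.
\end{proof}

Fix such a model. Consider a system whose parts are unions of cells. A tuple on it is \emph{admissible} if its labels form a union of colours and each entry has the cycle type of its model on every part. By \emph{renaming} a part we mean conjugating the whole tuple by a permutation of that part.

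\subsection{Splitting a part}
The next result says that all branch points outside one colour can be made to collide in such a way that, over the component of the target that carries them, the cover splits as prescribed.

\begin{prop}\label{split}
Let $T$ be full and admissible, with at least five colours, on a system with at most $\log_2d+1$ parts. Write one part as $\Delta=\Delta_1\sqcup\Delta_2$, where the $\Delta_i$ are non-empty unions of cells and $|\Delta_2|\geq4M$. Then, after renaming $\Delta$, we have $T\sim AC$. Here $A$ consists of any prescribed colour, and $C$ is full and admissible on the system in which $\Delta$ is replaced by $\Delta_1$ and $\Delta_2$.
\end{prop}

\begin{proof}
Number the cells of $\Delta$, beginning with those of $\Delta_1$. Let $z=\pi(T)$. List the points of $\Delta$ along the cycles of $z^{-1}$, and let $Y_j$ consist of the first $jm$ points. Then $Y_j\subset Y_{j+1}^z$. We say that $AC$ is in \emph{position $j$} if the following hold.
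\begin{itemize}
\item The entries of $C$ preserve $Y_j$, and have there the cycle type of their models on the first $j$ cells. Moreover $C$ is full on the system with $Y_j$ separated from the rest of $\Delta$.
\item $A$ is one colour. Its entries preserve $Y_{j+1}$, and have there the cycle type of their models on the first $j+1$ cells.
\item If $j\geq1$, then $A$ does not preserve the partition $\{Y_j,Y_{j+1}\setminus Y_j\}$.
\end{itemize}
Position $0$ is reached by extracting any colour. We show how to pass from position $j$ to position $j+1$ when $jm<|\Delta_1|$, with any colour $B$ of $C$ as the new $A$. This proves the proposition.

Put
$$J=Y_{j+1}\setminus Y_j,\qquad J_+=Y_{j+2}^z\setminus Y_{j+1}.$$
Both sets have $m$ points. Until Step 4 we work inside $C$, and all sets are subsets of $\Delta\setminus Y_j$. An entry is \emph{clean} if it preserves $J$ and has there the cycle type of its model on cell $j+1$. It is \emph{standard} on a set $H$ of size $M$ if it preserves $H$ and has there the cycle type of its model on cells $j+1,\dots,j+3m+1$.

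\emph{Step 1.} Two extractions give $C\sim SBF$, where $F$ is one colour and
\begin{itemize}
\item[($*$)] $S$ is clean, contains at least two whole colours, and is full on the system with $J$ also separated. The block $B$ is standard and full on some set $H\supset J$ of size $M$.
\end{itemize}

\emph{Step 2. We transfer the first entry $x$ of $F$ to $S$ while keeping $(*)$.}
Let $u=\pi(B)$ and $E_0=J\cup J^u\subset H$. The entry $x$ is conjugate to its model, so $\Delta\setminus Y_j$ is a union of $x$-invariant sets of size $m$ that correspond to the remaining cells. Choose a union $H'$ of $3m+1$ of these sets that contains $E_0\cup J_+$ and includes the set corresponding to cell $j+1$. Choose also a set $E$ of size $M$ with $E\cap H=E\cap H'=E_0$.

From $S$, extract to the right a colour that is clean, standard on $E$, and full on the system with $E\setminus J$ also separated. By Theorem~\ref{mixing} and (H1), we may assume that this colour ends in a block $W$ whose product $w$ preserves $J^u$ and maps $H'\setminus E$ onto $H\setminus E$. These conditions only prescribe images of subsets, and they can be met with either parity on each part. They imply $H'^w=H$. Now
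$$WB\sim B'W\sim W'B',\qquad\text{where}\quad B'=B^{w^{-1}},\quad u'=\pi(B'),\quad W'=W^{u'^{-1}}.$$
The block $B'$ is standard and full on $H'$. We have $J^{u'}=J^{wuw^{-1}}=J^u$. Hence $W'$ is standard on the set $E'=E^{u'^{-1}}$, which contains $J$, and $\pi(W')$ preserves $J$.

What is left of $S$ is full and contains a whole colour. By Theorem~\ref{mixing} we may assume that it ends in a block $V$ whose product $v$ maps $H'\setminus J$ onto $E'\setminus J$, and that it is still full without $V$. Then
$$VW'\sim W''V\sim V^{\pi(W'')^{-1}}W'',\qquad\text{where }W''=W'^{\,v^{-1}}.$$
The new conjugate of $V$ is clean, because $\pi(W'')$ preserves $J$. The block $W''$ is standard on $H'$.

Every entry of $W''B'(x)$ now preserves $H'$. The restriction of this block to $H'$ is full and has weight at least $30L$. Choose clean permutations of $H'$ of the right cycle types for the labels of $W''$ and $x$. By Lemma~\ref{exist}, we can follow them by a full tuple on the colour $B$ so as to obtain the same lifting invariant on $H'$. Since $M\leq k-12$, Corollary~\ref{smallsupport} supplies Hurwitz moves that make this change on $H'$. We apply the same moves to the block itself.

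This restores $(*)$ with $H'$ in place of $H$. Repeating the step, we reach $C\sim SB$ with $(*)$ and $H\supset J\cup J_+$.

\emph{Step 3. We make $B$ preserve $J\cup J_+$.}
From $S$, extract to the right a colour $U$ that is clean and standard on $H$. Let $u$ now denote the restriction of $\pi(UB)$ to $H$. The blocks $A$ and $S$ preserve $Y_{j+1}$, so
$$Y_j\cup J^u=Y_{j+1}^z\subset Y_{j+2}^z.$$
Thus $J^u\subset J\cup J_+$, and we can write $u=u_1u_2$ with $u_1$ preserving $J$ and $u_2$ preserving $J\cup J_+$.

A transposition supported in $J$, in $J_+$ or in $H\setminus(J\cup J_+)$ can be shifted from one factor to the other. So we may assume that $u_1$ is even on $J$ and on its complement in $H$, and that $u_2$ is even on $J\cup J_+$ and on its complement. Here we use that $u$ is even, since the models of each colour have product $1$.

Apply Lemma~\ref{exist} on each of these four sets. We obtain a clean tuple on the colour $U$ with product $u_1$. We also obtain a tuple on the colour $B$ with product $u_2$, which is full on $J\cup J_+$ and has there the model types of cells $j+1$ and $j+2$. Together they are full on $H$. Since the lemma allows either lifted product on $J\cup J_+$, we can match the lifting invariant of $UB$ on $H$. Corollary~\ref{smallsupport} again realises the change by Hurwitz moves.

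\emph{Step 4.} We now have $T\sim ASB\sim B^{g^{-1}}AS$, where $g=\pi(AS)=z\,\pi(B)^{-1}$. The entries of $B$ preserve $Y_j\cup J\cup J_+=Y_{j+2}^z$, so those of $B^{g^{-1}}$ preserve $Y_{j+2}$. Moreover $g$ preserves $Y_{j+1}$ and $B$ is full on $J\cup J_+$. Hence $B^{g^{-1}}$ does not preserve the partition $\{Y_{j+1},Y_{j+2}\setminus Y_{j+1}\}$.

The group generated by $AS$ contains $\Alt(Y_j)$ and $\Alt(J)$. If $j\geq1$, some entry of $A$ maps one of the sets $Y_j$ and $J$ onto a set that meets both. So this group contains $\Alt(Y_{j+1})$. The block $S$ supplies the alternating groups of the other parts, and we have reached position $j+1$.
\end{proof}

\section{Irreducibility of Hurwitz spaces}

\subsection{Induction on the degree}

\begin{prop}\label{induct}
Let $T$ be full and admissible with at least $30(h+1)$ colours. Let $\Delta$ be a part made of at most $2^h$ cells, and suppose that there are at most $\log_2d-h$ other parts. Then, after renaming $\Delta$, we have $T\sim AT'$. Here $A$ consists of any prescribed colour, and $T'$ agrees with the model on $\Delta$ and is full on the other parts.
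\end{prop}

\begin{proof}
If $|\Delta|\leq10M$, this is Corollary~\ref{extract} with $E=\Delta$. Otherwise write $\Delta=\Delta_1\sqcup\Delta_2$ with at most $2^{h-1}$ cells in each piece and $|\Delta_2|\geq5M$. We use induction on $h$.

\emph{Step 1. For tuples with at least $30h+3$ colours, the statement holds with three prescribed colours in place of $A$.}
Apply Proposition~\ref{split}, and then the induction hypothesis for $\Delta_1$. Now ignore $\Delta_1$ and apply the induction hypothesis for $\Delta_2$. Each of the three operations costs one colour. The last one does not change the entries on $\Delta_1$, because they commute there.

\emph{Step 2. On the single part $\Delta$, any set of at least $30h+28$ colours contains a reserve.}
Let each $I_j$ consist of four colours, choosing $I_6$ so that (R3) holds. Let $Z$ be the model on $30h$ further colours. Given a full tuple on $\Lambda_j$, extract one colour of $I_j$ as a full block. Apply Step 1 to the rest, giving up the other three colours of $I_j$. This produces a full tuple on $I_j$ followed by a conjugate of $Z$.

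The conjugator may be taken even, so (H2) turns this conjugate into $Z$. This proves (R1). Property (R2) follows by conjugating $Z$ and moving one of its non-trivial entries to the front.

\emph{Step 3.} Extract one colour $T_0$ from $T$ as a full block, and apply Step 1 to the rest. We get a block that agrees with the model on $\Delta$ and is full on the other parts. Working on those other parts, extract from it one colour $T_1$, different from the prescribed one, that is full on them. This colour still agrees with the model on $\Delta$. Place it at the right end.

The remaining block has at least $30h+29$ colours. It contains $T_0$, so it is full on $\Delta$. By Step 2, Proposition~\ref{cancel} and Lemma~\ref{exist}, Hurwitz moves within this block bring its restriction to $\Delta$ to the following form: the prescribed colour, followed by the model on all its other colours. These moves do not touch $T_1$, which gives fullness on the other parts.
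\end{proof}

\BraidThm*

\begin{proof}
Lifts can be carried along Hurwitz moves, so the condition is necessary.

For the converse, note that \eqref{hyp} gives the labels weight at least $(t+1)(\log d)^{200}$. If the bounded labels moving at most $k-12$ points have weight at least $30L$, apply Corollary~\ref{smallsupport}.

Otherwise set aside two labels for (R3), and apply Lemma~\ref{model} to the other bounded labels of large support. Let $\Delta$ be the union of all the cells and let $h=\lceil\log_2(d/m)\rceil$. Let $Z$ be the model on $30(h+1)$ colours, and let each $I_j$ consist of three further colours.

Take a full tuple on $\Lambda_j$, and extract one colour of $I_j$ as a full block. From the rest, extract everything except a second colour of $I_j$, so that it agrees with the model on $R$ and is full on $\Delta$. Apply Proposition~\ref{induct} to the restriction of this block to $\Delta$, giving up the third colour. This does not change the entries on $R$. The outcome is a full tuple on $I_j$ together with a conjugate of $Z$. As in Step 2 above, (R1) and (R2) follow. So the labels contain a reserve, and Proposition~\ref{cancel} applies.
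\end{proof}

\MainThm*

\begin{proof}
The components correspond to full tuples with product $1$ and cycle types $\underline\eta$, up to Hurwitz moves and conjugation by $S_d$. Such tuples exist by Lemma~\ref{exist}. The group $G$ that they generate is determined by the parities of the $\eta_i$.

Take two of them, with their labels in the same order. At most one of the classes splits in $A_d$. So after conjugating the second tuple we may assume that corresponding entries are conjugate in $G$. Choose conjugate lifts. Their products agree up to sign, and by Theorem~\ref{braid} it suffices to correct this sign.

If some $\eta_i$ has both an even part and a repeated part, Lemma~\ref{lifts} lets us change the sign. Suppose next that the only profile with an even part is one with distinct parts. The other entries then have odd order, and we use their lifts of odd order. The remaining entry $x$ is an even permutation. Conjugate the whole tuple by a cycle of $x$ of even length. This fixes $x$, preserves lifts of odd order, and negates $\tilde x$. So if we keep the original lift of $x$, the sign changes. In both cases the space is irreducible.

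Finally, if all parts are odd, the product of the lifts of odd order is an invariant in $\{\pm1\}$. By Theorem~\ref{braid} it determines the component, and by Lemma~\ref{exist} it takes both values.
\end{proof}

\subsection{Exceptional components}

\SharpThm*

\begin{proof}
Let $\mathcal N$ be the set of $(r+1)$-tuples of involutions that generate $A_5$ and have product $1$, taken up to automorphisms of $A_5$. Put $d=|\mathcal N|\leq15^{r+1}$. The two lifts of an involution to $\widetilde A_5$ are conjugate, so the lifting invariant is trivial here. The full monodromy theorem of~\cite{RV} then says that, for large $r$, the braid group $B_{r+1}$ acts on $\mathcal N$ through a group containing $\Alt(\mathcal N)$.

The square of a standard generator of $B_{r+1}$ conjugates two involutions by their product. So its cycles on $\mathcal N$ have length $1$, $3$ or $5$. It moves a class whenever the two involutions do not commute and the others generate $A_5$. The proportion of such classes tends to $4/5$ as $r$ grows.

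The pure braid group is normal in $B_{r+1}$, and the free group $F_r$ of motions of the last point is normal in the pure braid group. Both act non-trivially, so the image of $F_r$ contains $\Alt(\mathcal N)$. The standard generators of $F_r$ act by permutations $x_1,\dots,x_r$, all conjugate to the square just described. Their product acts by a simultaneous conjugation, hence trivially on $\mathcal N$. They define a cover in some $\Hur^*(\underline\eta)$ with $v(\eta_i)\geq d/2$ for all $i$. Its genus is at least $(r/4-1)d\geq cd\log d$.

The Hurwitz action of $B_r$ on $(x_1,\dots,x_r)$ is induced by conjugation inside $B_{r+1}$. So it changes this tuple only by simultaneous conjugation. The component of our cover therefore contains just one conjugacy class of tuples.

On the other hand, the class of $x_1$ has at least $|A_d|^{c'}$ elements for an absolute $c'>0$. By Liebeck and Shalev~\cite{LS}, there is an absolute $n_0$ such that every element of $A_d$ is a product of $n$ members of this class, for each $n\geq n_0$. For $r\geq5n_0$, the proof of Lemma~\ref{exist} then gives generating tuples with product $1$ and either value of the lifting invariant. In these tuples the product of the first $n_0$ entries can be any member of a generating pair of $A_d$. So each value of the invariant is taken by non-conjugate tuples, and there are at least three components.
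\end{proof}

\end{document}
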